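\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\cH{{\mathcal H}}
\def\cB{{\mathcal B}}
\def\eps{{\varepsilon}}
\DeclareMathOperator{\re}{Re}

\title{Trapping scaling for weakly unstable mixing layers and self-gravitating Vlasov equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the trapping scaling for symmetric mixing layers in the two-dimensional Euler equation and for the Jeans instability in the one-dimensional Vlasov--Poisson equation: a wave with a small growth rate $\gamma$ saturates at an amplitude comparable to $\gamma^2$. The upper bound holds for all times, and both bounds rest on the conservation laws.
\end{abstract}

\maketitle

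\section{Introduction}
Consider an ideal fluid in a channel of period $2\pi/k$ and half-width $b$. After multiplying time and the horizontal coordinate by $k$, the vorticity solves
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t\omega+\{\psi,\omega\}=0&\text{on }[0,\infty)\times\T\times(-b,b),\\
k^2\partial_x^2\psi+\partial_y^2\psi=\omega&\text{on }[0,\infty)\times\T\times(-b,b),\\
\psi=0&\text{for }y=\pm b,
\end{cases}
\end{equation}
where $\T=\R/2\pi\mathbb Z$, $\{\psi,\omega\}=\psi_y\omega_x-\psi_x\omega_y$, and the velocity is $u=(\psi_y,-k\psi_x)$. The boundary condition includes that the net flux through the channel vanishes, which a Galilean transformation always achieves. Data of class $C^1$ produce unique global classical solutions, see \cite{MP}.

Every shear flow $(U(y),0)$ is steady. We study the mixing layers, by which we mean the profiles
\begin{equation}\label{eq:U}
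U\in C^\infty([-b,b])\text{ odd},\qquad U'>0\quad\text{and}\quad K:=-U''/U>0\quad\text{on }[-b,b],
\end{equation}
for which the lowest Dirichlet eigenvalue of $-\partial_y^2-K$ is a negative number $-k_c^2$. The standard example is $U=\tanh y$ with $b\tanh b>1$. For $k$ slightly below $k_c$, the linearized equation has a mode that grows at a rate $\gamma$ comparable to $k_c-k$, see \cite{Lin03} and Lemma~\ref{lem:growing}. The question is how large this wave becomes.

From the physical side, the answer is expected to be the same for shear flows, collisionless plasmas and stellar systems. At an ordinary supercritical bifurcation the amplitude would be of order $\gamma^{1/2}$. Here, however, a wave of amplitude $\delta$ traps the resonant particles, which then turn over at frequency $\delta^{1/2}$. Growth should stop when this frequency reaches $\gamma$, that is, at $\delta\sim\gamma^2$. This prediction is known as the \emph{trapping scaling}. It goes back at least to O'Neil--Winfrey--Malmberg \cite{OWM}, competed for some time with the prediction $\gamma^{1/2}$ of \cite{SR}, and was supported by the simulations of \cite{Den}. Crawford \cite{Cr} derived it from formal expansions on the unstable manifold. It was obtained by matched asymptotics for shear flows in \cite{CS,GL}, and by formal or numerical methods for attractive Vlasov equations in \cite{IVR,OY,BMY}. A survey is given in \cite{BMT}.

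To our knowledge, the trapping scaling has not been proved for the Euler equation or for a Vlasov equation. The nonlinear instability theorems \cite{GS,Gr,Lin04} show that solutions leave some neighbourhood of the equilibrium, but they neither track its size as $\gamma\to0$ nor limit the later growth. Shepherd \cite{Sh} obtained rigorous saturation bounds by comparison with a nearby stable flow, and Ishioka--Yoden \cite{IY} computed bounds numerically from the Casimirs. These are upper bounds only. Our first result determines the order of the saturation amplitude.

\begin{theorem}\label{thm:euler}
Let $U$ be a mixing layer. There exist $c,C>0$ such that the following holds for all $k<k_c$ close enough to $k_c$, and all $\omega_0\in C^1$ with the same integral as $U'$. If $\|\omega_0-U'\|_2\le c\gamma^{5/2}$, then
\[
\sup_{t\ge0}\|u_t-(U,0)\|_2\le C\gamma^2 .
\]
If $\omega_0=U'+sp$, where the component $a(p)$ of $p$ along the growing mode is not zero, then for all sufficiently small $s\ne0$
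\[
c\gamma^2\le\sup_{t\ge0}\|u_t-(U,0)\|_2\le C\gamma^2 .
\]
\end{theorem}

The linear functional $a$ is defined in \eqref{eq:a}. The same law governs the gravitational Vlasov--Poisson equation
\begin{equation}\label{eq:vlasov}
\partial_tf+v\,\partial_xf-\partial_x\phi\,\partial_vf=0,\qquad
\partial_x^2\phi=\kappa\int_\R(f-\bar f)\,\mathrm dv,\qquad (x,v)\in\T\times\R,
\end{equation}
where $f\ge0$ has the same mass as the equilibrium $\bar f=F(v^2/2)$. We assume that
\begin{equation}\label{eq:F}
F\in C^2([0,\infty)),\qquad F'<0,\qquad\sup_{E\ge0}\,(1+E)^3\big(|F|+|F'|+|F''|\big)<\infty .
\end{equation}
The Jeans instability sets in at $\kappa_c=\big(\int_\R|F'(v^2/2)|\,\mathrm dv\big)^{-1}$, with a growth rate $\gamma$ comparable to $\kappa-\kappa_c$. Keeping only the Fourier modes $\pm1$ of $\phi$ gives the Hamiltonian mean field (HMF) model.

\begin{theorem}\label{thm:vlasov}
Assume \eqref{eq:F}, and consider \eqref{eq:vlasov} or the HMF model. There exist $c,C>0$ such that the following holds for all $\kappa>\kappa_c$ close enough to $\kappa_c$. If $f_0=\bar f+sp$, where $p\in C^1_c$ has zero integral and $a(p)\neq0$, then for all sufficiently small $s\ne0$
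\[
c\gamma^2\le\sup_{t\ge0}\|\partial_x\phi_t\|_{L^2(\T)}\le C\gamma^2 .
\]
If $\bar f=e^{-v^2/2}/\sqrt{2\pi}$ and $f_0=(1+s\cos x)\bar f$ with $0<s\le\gamma^{5/2}$, then
\[
c\gamma^2\le\limsup_{t\to\infty}\|\partial_x\phi_t\|_{L^2(\T)}\le\sup_{t\ge0}\|\partial_x\phi_t\|_{L^2(\T)}\le C\gamma^2 .
\]
\end{theorem}

Both theorems follow from a single quantitative statement, whose notation is set up in Section~\ref{sec:prelim}. In it, $\rho_0$ is the initial perturbation and $\eps$ is its size, measured by a relative entropy. The number $\cH\le\eps^2$ is the conserved free energy, and $\|\phi\|$ is the energy norm of the perturbation of the stream function or of the potential.

\begin{theorem}\label{thm:main}
In each of the models above there exist $c_*,c,C>0$, depending only on the equilibrium, with the following property. Let the parameter be on the unstable side of the threshold and close enough to it, and take a classical solution with $\int\rho_0=0$ and $\eps\le\gamma^{5/2}$.
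\begin{enumerate}
\item[(i)] For all $t\ge0$ we have $\|\phi_t\|\le C\gamma^2$.
\item[(ii)] If $0<\eps^2\le c_*\gamma^3|a(\rho_0)|$, then $\|\phi_t\|\ge c\gamma^2$ for some $0\le t\le\frac2\gamma\log\frac1{|a(\rho_0)|}$.
\item[(iii)] If $\cH<0$, then every closed time interval of length $\frac2\gamma\log\frac1{|\cH|}$ contains a time at which $\|\phi_t\|\ge c\gamma^2$.
\end{enumerate}
\end{theorem}

Our method comes from the work of Delgadino and Melzi \cite{DM} on Rossby--Haurwitz waves, which builds on Wirosoetisno--Shepherd \cite{WS} and Elgindi \cite{El}, see also \cite{WWZ}. There, an energy--Casimir functional confines the solution to the neighbourhood of a finite dimensional space on which the functional is degenerate. Further Casimirs then locate the solution inside that space. We apply these two steps to an equilibrium that is \emph{unstable}. The functional is now slightly negative on the critical modes, so a wave of amplitude $\delta$ allows a remainder of size $\gamma^{1/2}\delta$ and no more. For the second step we replace the polynomial Casimirs of \cite{DM} by one that detects values above the maximum of the equilibrium. The critical wave alone would exceed this maximum by about $\delta$ on a set of area about $\delta^{1/2}$. The remainder has to cancel the excess, so that
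\[
\delta^{5/4}\lesssim\gamma^{1/2}\delta,\qquad\text{or equivalently}\qquad\delta\lesssim\gamma^2 .
\]
For the lower bound, the same control of the remainder shows that the growing and decaying modes obey their linear equations up to an error $\delta^2/\gamma$. This error is negligible until $\delta\sim\gamma^2$.

Several other ingredients have earlier sources. Splitting the energy--Casimir functional by a Legendre transform is a device of Wolansky--Ghil \cite{WG}. The positivity of the energy transversally to the growing and decaying modes is the principle behind the linear theory of Lin--Zeng \cite{LZ}. Half-integer powers of the amplitude, produced by the Casimirs, appear in the formal theory of Ogawa--Yamaguchi \cite{OY}. We stress that our method needs an attractive interaction, and that the trapping scaling for electrostatic plasmas remains open, see Section~\ref{sec:remarks}.

In Section~\ref{sec:prelim} we write the models in a common form and describe their conservation laws and critical modes. The three theorems are proved in Section~\ref{sec:main}.

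\section{Notations and preliminaries}\label{sec:prelim}
Section~\ref{sec:form} gives the common formulation, Section~\ref{sec:cons} recalls the conserved quantities, and Section~\ref{sec:modes} contains two lemmas on the linearized problem. The constants $c,C>0$ depend only on the equilibrium, and $o(1)$ refers to the limit in which the parameter tends to its threshold.

\subsection{A common formulation}\label{sec:form}
The phase space is $\T\times I$, with $I=(-b,b)$ or $I=\R$. An integral without a differential is taken over $\T\times I$ with respect to $\mathrm dx\,\mathrm dy/2\pi$, and $\|\cdot\|_2$ is the associated norm. Each model has the form
\begin{equation}\label{eq:common}
\partial_tq+\{h+\phi,q\}=0,\qquad\phi\in V,\qquad D(\phi,\zeta)=-\int\rho\,\zeta\quad\forall\zeta\in V,
\end{equation}
where $h=h(y)$, the equilibrium is $\bar q=F(h)$, and $\rho=q-\bar q$ has zero integral. We write $U=h'$ and $w=-F'(h)>0$.

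For the Euler equation, $q=\omega$, $h(y)=\int_0^yU$, and $\phi=\psi-h$ up to a constant. The space $V$ consists of the $H^1$ functions that equal one and the same constant on both walls, and
\[
D(\phi,\zeta)=\int(k^2\phi_x\zeta_x+\phi_y\zeta_y).
\]
The functions $\bar q=U'$ and $h$ are smooth and even, $h$ increases on $[0,b]$, and $h''(0)>0$. Hence $\bar q=F(h)$ for a smooth $F$ on $[0,h(b)]$, and differentiation gives $w=K$. We extend $F$ smoothly to $\R$, with $F'<0$ and $F''$ compactly supported.

For the Vlasov equation, $y=v$, $q=f$ and $h=y^2/2$. The space $V$ is $H^1(\T)$, or $\operatorname{span}\{1,\cos x,\sin x\}$ for the HMF model, and
\[
D(\phi,\zeta)=\frac1{2\pi\kappa}\int_\T\phi_x\zeta_x\,\mathrm dx .
\]
We fix a $C^2$ extension of $F$ to $\R$ with $F'<0$ and $F'$ constant near $-\infty$. A classical solution is a $C^1$ solution for which $(1+|v|)^4(|f|+|\nabla f|)$ is bounded locally uniformly in time. The force is bounded in terms of the mass, and the method of characteristics gives a unique global solution for data in this class.

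In all cases $h$ is even, $h(0)=0$, $c\le U'\le C$, the derivatives $F'$ and $F''$ are bounded, and $w\in L^1(I)$. Constants do not affect the dynamics, so we normalize $\phi$ to lie in
\[
V_0=\Big\{\zeta\in V:\int w\zeta=0\Big\},\qquad\|\zeta\|:=D(\zeta,\zeta)^{1/2}.
\]
On $V_0$ this norm is equivalent to that of $H^1(\T\times I)$ for the Euler equation, and to that of $H^1(\T)$ for the Vlasov equation. Therefore, for $\zeta\in V_0$ and any weight $\mu=\mu(y)$,
\begin{equation}\label{eq:trace}
\sup_{y\in I}\|\zeta(\cdot,y)\|_{L^2(\T)}\le C\|\zeta\|,\qquad
\|\mu\nabla\zeta\|_2\le C(\|\mu\|_2+\|\mu\|_\infty)\|\zeta\| .
\end{equation}
Let $P$ be a primitive of $-F$, chosen to vanish at $+\infty$ in the Vlasov case. For $\zeta\in V_0$ with $\|\zeta\|\le1$, Taylor's formula gives
\begin{equation}\label{eq:cubic}
\int\Big|P(h+\zeta)-P(h)+F(h)\zeta-\tfrac12w\zeta^2\Big|\le C\|\zeta\|^3 .
\end{equation}
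Here we use $H^1\subset L^3$ in the Euler case. In the Vlasov case we use $H^1(\T)\subset L^\infty$ and the decay of $F''$.

\subsection{Conserved quantities}\label{sec:cons}
The flow preserves area, so it conserves all the Casimirs $\int\Phi(q)$. It also conserves $\int h\rho-\frac12\|\phi\|^2$. In the Vlasov case this is the total energy, up to a constant. In the Euler case $h\in V$, so the kinetic energy equals $\frac12D(h,h)-\int h\rho+\frac12\|\phi\|^2$.

Define
\[
G(q)=\sup_{E\in\R}\big(-qE-P(E)\big),\qquad B(q,E)=G(q)+qE+P(E)\ge0 .
\]
The function $G$ is finite on $\R$ in the Euler case and on $[0,\infty)$ in the Vlasov case. We have $B(F(E),E)=0$ and $G''(F(E))=-1/F'(E)$. The size of the initial perturbation and the free energy are
\begin{equation}\label{eq:H}
\eps^2=\int B(q_0,h),\qquad\cH=\int B(q_t,h)-\frac12\|\phi_t\|^2 .
\end{equation}
When $\eps<\infty$, the quantity $\cH$ is independent of $t$, and $\cH\le\eps^2$. In the Euler case, $\eps$ is comparable to $\|\rho_0\|_2$.

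\begin{lemma}\label{lem:dual}
For all admissible $q$ and all $E,\sigma\in\R$,
\begin{equation}\label{eq:dual}
\sigma\big(q-F(E)\big)\le B(q,E)+P(E-\sigma)-P(E)-\sigma F(E),
\end{equation}
\begin{equation}\label{eq:L2}
|q-F(E)|^2\le C\,B(q,E).
\end{equation}
Moreover, if $\eps\le1$, then $\|\rho_0\|_2+\|\phi_0\|\le C\eps$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:dual} is a rearrangement of $B(q,E-\sigma)\ge0$. Since $P''=-F'$ is bounded, its right-hand side is at most $B(q,E)+C\sigma^2$. Optimizing in $\sigma$ gives \eqref{eq:L2}, and hence $\|\rho_0\|_2\le C\eps$. If $\phi_0\ne0$, we integrate \eqref{eq:dual} with $q=q_0$, $E=h$ and $\sigma=-\eps\phi_0/\|\phi_0\|$. By \eqref{eq:common}, the left-hand side is $\eps\|\phi_0\|$. By \eqref{eq:trace} and \eqref{eq:cubic}, the right-hand side is at most $C\eps^2$.
\end{proof}

\subsection{The neutral and the growing mode}\label{sec:modes}
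We extend $D$ bilinearly to complex functions. The first lemma isolates the two directions in which the free energy fails to be positive.

\begin{lemma}\label{lem:neutral}
Near the threshold and on its unstable side, there exist $g>0$, comparable to $k_c-k$ or to $\kappa-\kappa_c$, and an even function $\chi(y)$ with
\[
\int_Iw\chi^2\,\mathrm dy=1,\qquad|\chi|+|\chi'|\le C,\qquad\chi(0)\ge c,
\]
such that $\chi\cos x,\ \chi\sin x\in V_0$ and
\begin{equation}\label{eq:neutral}
D(\chi e^{\pm ix},\zeta)=(1-g)\int w\chi e^{\pm ix}\zeta\qquad\forall\zeta\in V .
\end{equation}
Moreover, every real $\zeta\in V_0$ with $\int w\chi e^{ix}\zeta=0$ satisfies
\begin{equation}\label{eq:gap}
\|\zeta\|^2-\int w\zeta^2\ge c\|\zeta\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
In the Vlasov case, take $\chi=\kappa_c^{1/2}$ and $1-g=\kappa_c/\kappa$. The function $\zeta$ in \eqref{eq:gap} only contains Fourier modes $|n|\ge2$, so $\int w\zeta^2\le\frac\kappa{4\kappa_c}\|\zeta\|^2$.

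In the Euler case, let $\Lambda(k)$ be the lowest Dirichlet eigenvalue of $-\chi''+k^2\chi=\Lambda K\chi$, and let $\chi>0$ be the normalized eigenfunction. Both depend smoothly on $k$, and $\chi$ is even. We have $\Lambda(k_c)=1$ and $\Lambda'(k)=2k\int_I\chi^2\,\mathrm dy>0$, and we set $g=1-\Lambda(k)$.

For \eqref{eq:gap} we must bound the remaining eigenvalues of $D$ relative to $\int K\zeta^2$ on $V_0$ from below by $1+c$. We separate the Fourier modes in $x$. For $|n|=1$ the bound holds because $\Lambda$ is simple, and for $|n|\ge2$ because $\Lambda(2k_c)>1$.

For $n=0$ the problem does not involve $k$, and it splits into odd and even functions of $y$. An eigenfunction solves $-\zeta''=\lambda K\zeta$, with $\zeta(b)=0$ in the odd case. In the even case it satisfies $\zeta'(b)=0$ and $\int_0^bK\zeta\,\mathrm dy=0$. In both cases $\zeta$ has a last zero $y_0\in[0,b)$, and we may assume that $\zeta>0$ on $(y_0,b)$. Using $-U''=KU$, we find
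\[
(\lambda-1)\int_{y_0}^bK\zeta U\,\mathrm dy=\zeta(b)U'(b)-\zeta'(b)U(b)+\zeta'(y_0)U(y_0).
\]
The three terms on the right are nonnegative, and one of the first two is positive. Thus $\lambda>1$.
\end{proof}

We decompose the potential as
\begin{equation}\label{eq:split}
\phi=\phi_1+\phi_\perp,\qquad\phi_1=2\chi\re(Ae^{ix}),\qquad A=\int w\chi e^{-ix}\phi,\qquad\delta=|A| .
\end{equation}
The two parts are orthogonal for both $D$ and $\int w\,\cdot\,\cdot$, and $\phi_\perp$ satisfies \eqref{eq:gap}. In particular $\|\phi\|^2=2(1-g)\delta^2+\|\phi_\perp\|^2$.

The existence of the growing mode is classical. We include a proof because we need the shape of the mode in the critical layer. Set
\[
\beta=\frac{\pi w(0)\chi(0)^2}{U'(0)}\in[c,C].
\]

\begin{lemma}\label{lem:growing}
For $g$ small there exist $\gamma>0$ and a complex function $\xi(y)$, with $|\xi|+|\xi'|\le C$ and $\xi e^{\pm ix}$ in the complexification of $V$, such that
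\begin{equation}\label{eq:rayleigh}
D(\xi e^{\pm ix},\zeta)=\int w\,\frac{iU}{\gamma+iU}\,\xi e^{\pm ix}\zeta\qquad\forall\zeta\in V .
\end{equation}
We have $g=(\beta+o(1))\gamma$, and the function $\vartheta=\re\frac{\xi}{\gamma+iU}$ satisfies
\begin{equation}\label{eq:theta}
\|\vartheta\|_{L^1(I)}+\gamma\|\vartheta\|_\infty\le C,\qquad
\int_Iw\chi\vartheta\,\mathrm dy=\beta+o(1),\qquad
\gamma\int_Iw\vartheta^2\,\mathrm dy=\frac\beta2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
At first we treat $\gamma>0$ as a small free parameter. In the Vlasov case we take $\xi=\chi$. Since $\frac{iU}{\gamma+iU}=1-\frac\gamma{\gamma+iU}$ and $w$ is even, \eqref{eq:rayleigh} reduces to
\begin{equation}\label{eq:disp}
g=\gamma\int_Iw\chi\vartheta\,\mathrm dy .
\end{equation}

In the Euler case, \eqref{eq:rayleigh} is Rayleigh's equation
\[
\int_I(\xi'\zeta'+k^2\xi\zeta-K\xi\zeta)\,\mathrm dy+\gamma\int_I\frac{K\xi\zeta}{\gamma+iU}\,\mathrm dy=0\qquad\forall\zeta\in H^1_0(I).
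\]
Let $X=\{\zeta\in H_0^1(I):\int_IK\chi\zeta\,\mathrm dy=0\}$. The first form is uniformly coercive on $X$ by \eqref{eq:gap}, and the second has norm $O(\gamma\log\frac1\gamma)$ on $H^1_0(I)$. Hence there is a unique $\xi\in\chi+X$ that solves the equation for all $\zeta\in X$. It is continuous in $\gamma$, and $\|\xi-\chi\|_{H^1}\le C\gamma\log\frac1\gamma$. Uniqueness gives $\xi(-y)=\overline{\xi(y)}$. By this symmetry, the one remaining equation, obtained from $\zeta=\chi$, is again \eqref{eq:disp}.

In both cases
\[
\vartheta=\frac{\gamma\chi}{\gamma^2+U^2}+O\Big(\frac{\gamma\log(1/\gamma)}{\gamma+|y|}\Big),
\]
and the error term is absent when $I=\R$. This error tends to zero in $L^1(I)$, and so does its square multiplied by $\gamma$. In the main term we substitute $y=\gamma z$ and use $|U(y)|\ge c|y|$, together with
\[
\int_\R\frac{\mathrm dz}{1+z^2}=\pi,\qquad\int_\R\frac{\mathrm dz}{(1+z^2)^2}=\frac\pi2 .
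\]
This gives \eqref{eq:theta} as $\gamma\to0$, uniformly for small $g$. By the intermediate value theorem, \eqref{eq:disp} has a solution $\gamma\in[g/2\beta,2g/\beta]$, and then $g=(\beta+o(1))\gamma$. Finally, in the Euler case Rayleigh's equation bounds $\xi''$, and hence $\xi'$.
\end{proof}

In terms of $\rho$, equation \eqref{eq:common} reads
\begin{equation}\label{eq:rho}
\partial_t\rho+U\partial_x(\rho+w\phi)+\{\phi,\rho\}=0 .
\end{equation}
By \eqref{eq:rayleigh}, its linearization is solved by $\phi=e^{\gamma t+ix}\xi$ and $\rho=-\frac{iUw}{\gamma+iU}\phi$. This is the growing mode of the introduction. The components of a perturbation along it and along its decaying counterpart are measured by
\begin{equation}\label{eq:a}
a_\pm=\int\theta_\pm\rho,\qquad\theta_+=\frac{\xi e^{-ix}}{\gamma+iU},\qquad\theta_-=\frac{\bar\xi e^{-ix}}{\gamma-iU},\qquad a(p):=\int\theta_+p .
\end{equation}

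\section{Saturation of the instability}\label{sec:main}
Following the two steps of \cite{DM}, we first confine the solution near the family of states $F(h+\phi_1)$, and then use another Casimir to restrict its position in this family. Throughout, $g$ is small and $\eps\le\gamma^{5/2}$. We set
\[
r=q-F(h+\phi),\qquad\cB=\int B(q,h+\phi),
\]
so that $\|r\|_2^2\le C\cB$ by \eqref{eq:L2}.

\begin{lemma}\label{lem:step1}
There exists $\tau>0$, depending only on the equilibrium, such that at any time at which $\|\phi\|\le\tau$,
\begin{equation}\label{eq:step1}
\cB+c\|\phi_\perp\|^2\le g\delta^2+\cH+C\delta^3 .
\end{equation}
\end{lemma}

\begin{proof}
We have $B(q,h)=B(q,h+\phi)-q\phi-P(h+\phi)+P(h)$, and $\int q\phi=\int F(h)\phi-\|\phi\|^2$ by \eqref{eq:common}. Inserting this in \eqref{eq:H} gives
\[
\cH=\cB+\frac12\|\phi\|^2-\int\big(P(h+\phi)-P(h)+F(h)\phi\big).
\]
By \eqref{eq:cubic}, followed by Lemma~\ref{lem:neutral},
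\[
\cH\ge\cB+\frac12\Big(\|\phi\|^2-\int w\phi^2\Big)-C\|\phi\|^3
\ge\cB-g\delta^2+c\|\phi_\perp\|^2-C\delta^3-C\|\phi_\perp\|^3 .
\]
The last term is absorbed when $\tau$ is small.
\end{proof}

Because of the sign of $g$, this estimate alone does not bound $\delta$. The missing information is carried by the Casimir $\int(q-F(0))_+^2$.

\begin{lemma}\label{lem:step2}
If $\tau$ is small enough, then at any time at which $\|\phi\|\le\tau$,
\begin{equation}\label{eq:step2}
\delta^{5/2}\le C\big(\cB+\|\phi_\perp\|^2+\eps^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $h\ge0$, we have $\bar q\le F(0)$. Conservation of the Casimir and Lemma~\ref{lem:dual} give
\begin{equation}\label{eq:casimir}
\int(q-F(0))_+^2=\int(q_0-F(0))_+^2\le\|\rho_0\|_2^2\le C\eps^2 .
\end{equation}
Assume that $\delta>0$, and consider the set
\[
S=\big\{(x,y):\ |y|\le c_1\delta^{1/2},\ \re(Ae^{ix})\le-\delta/2\big\},
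\]
whose measure is $\frac23c_1\delta^{1/2}$. On $S$ we have $h\le Cc_1^2\delta$ and $\phi_1\le-\chi(y)\delta$. If $c_1$ and $\tau$ are small, it follows that $h+\phi_1\le-\chi(0)\delta/4$ on $S$. As $F'(0)<0$, we obtain $F(h+\phi_1)\ge F(0)+c\delta$ there. Since $F$ is Lipschitz and $q=F(h+\phi)+r$, we deduce that
\[
c\delta\le(q-F(0))_++|r|+C|\phi_\perp|\qquad\text{on }S .
\]
We square this inequality and integrate over $S$. The three terms on the right are controlled by \eqref{eq:casimir}, \eqref{eq:L2} and \eqref{eq:trace} respectively.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
At any time at which $\|\phi\|\le\tau$, the two lemmas and $\cH\le\eps^2$ give
\[
\delta^{5/2}\le C\big(g\delta^2+\eps^2+\delta^3\big).
\]
We decrease $\tau$ so that the cubic term is absorbed by the left-hand side. Young's inequality then yields $\delta^{5/2}\le C(g^5+\eps^2)\le C\gamma^5$. Returning to \eqref{eq:step1}, we get $\|\phi_\perp\|^2\le C\gamma^5$. We have shown that
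\[
\|\phi_t\|\le\tau\quad\Longrightarrow\quad\|\phi_t\|\le C\gamma^2 .
\]
For small $g$ we have $C\gamma^2<\tau$, and $\|\phi_0\|\le C\eps<\tau$ by Lemma~\ref{lem:dual}. Since $\|\phi_t\|$ is continuous in $t$, the bound holds for all $t\ge0$.\qed

\subsection{Proof of Theorem~\ref{thm:main}(ii) and (iii)}
Let $\cH_+=\max(\cH,0)$ and
\[
m=\big(\delta^2+\cH_+/\gamma\big)^{1/2}.
\]
By part (i), $\delta^3=o(1)\gamma\delta^2$. Lemmas~\ref{lem:step1} and~\ref{lem:growing} therefore give, for all $t\ge0$,
\begin{equation}\label{eq:apriori}
\cB\le(\beta+o(1))\gamma\delta^2+\cH_+,\qquad\|r\|_2+\|\phi_\perp\|\le C\gamma^{1/2}m,\qquad\|\phi\|\le Cm .
\end{equation}
By \eqref{eq:L2} and \eqref{eq:H}, we also have $\|\rho\|_2^2\le C(\cH_++\|\phi\|^2)\le Cm^2$. Since $\|\theta_\pm\|_2\le C\gamma^{-1/2}$, it follows that
\begin{equation}\label{eq:crude}
|a_\pm|\le C\gamma^{-1/2}\|\rho\|_2\le C\gamma^{-1/2}m .
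\end{equation}
The next two lemmas reduce the dynamics to a perturbed linear saddle.

\begin{lemma}\label{lem:ode}
We have $\dot a_\pm=\pm\gamma a_\pm+N_\pm$, where $|N_\pm|\le Cm^2/\gamma$.
\end{lemma}

\begin{proof}
We test \eqref{eq:rho} against $\theta_\pm$. No boundary terms appear, because the flow is tangent to the walls, or because $\rho$ decays in $v$. Thus
\[
\dot a_\pm=-\int iU\theta_\pm(\rho+w\phi)+N_\pm,\qquad N_\pm=\int\{\phi,\theta_\pm\}\rho .
\]
Using $iU\theta_+=\xi e^{-ix}-\gamma\theta_+$ and \eqref{eq:common}, we find
\[
-\int iU\theta_+(\rho+w\phi)=\gamma a_++D(\phi,\xi e^{-ix})-\int w\frac{iU}{\gamma+iU}\xi e^{-ix}\phi=\gamma a_+,
\]
where the last step is \eqref{eq:rayleigh}. For $a_-$ we use $iU\theta_-=\gamma\theta_--\bar\xi e^{-ix}$ and the complex conjugate of \eqref{eq:rayleigh}.

Let $\mu(y)=(\gamma^2+y^2)^{-1/2}$, so that $\|\mu\|_2\le C\gamma^{-1/2}$ and $\|\mu\|_\infty=\gamma^{-1}$. We have $|\{\phi,\theta_\pm\}|\le C\mu^2|\nabla\phi|$. Indeed, $\phi_y=\xi'=0$ in the Vlasov case, and $\mu\le C\mu^2$ in the Euler case. By \eqref{eq:trace}, \eqref{eq:apriori} and $|\rho|\le|r|+C|\phi|$,
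\begin{align*}
\|\mu\nabla\phi\|_2&\le C\gamma^{-1/2}\delta+C\gamma^{-1}\|\phi_\perp\|\le C\gamma^{-1/2}m,\\
\|\mu\rho\|_2&\le\gamma^{-1}\|r\|_2+C\gamma^{-1/2}\|\phi\|\le C\gamma^{-1/2}m .
\end{align*}
The bound on $N_\pm$ follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:control}
We have $m\le C\big(|a_+|+|a_-|+(\cH_+/\gamma)^{1/2}\big)$.
\end{lemma}

\begin{proof}
Let $\sigma=\vartheta(y)\re(Ae^{ix})$. Since $\theta_++\theta_-=2\vartheta e^{-ix}$,
\begin{equation}\label{eq:c1}
\int\sigma\rho=\frac12\re\big(\bar A(a_++a_-)\big)\ge-\frac\delta2\big(|a_+|+|a_-|\big).
\end{equation}
On the other hand, $\rho=r-w\phi_1-w\phi_\perp+O(\phi^2)$, and $\int\sigma w\phi_1=\delta^2\int_Iw\chi\vartheta\,\mathrm dy$. By \eqref{eq:theta} and \eqref{eq:trace}, the last two terms in this expansion contribute at most $C\delta(\|\phi_\perp\|+\|\phi\|^2)$ to $\int\sigma\rho$. By \eqref{eq:apriori} and part (i), this is $o(1)m^2$. Hence
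\begin{equation}\label{eq:c2}
\int\sigma\rho\le\int\sigma r-\beta\delta^2+o(1)m^2 .
\end{equation}

It remains to show that $\int\sigma r$ cancels only a fixed fraction of $\beta\delta^2$. We apply \eqref{eq:dual} with $E=h+\phi$ and with $2\gamma\sigma$ in place of $\sigma$. Since $P''(h+z)\le w+C|z|$, we obtain
\[
2\gamma\int\sigma r\le\cB+2\gamma^2\int\sigma^2\big(w+C|\phi|+C\gamma|\sigma|\big).
\]
By \eqref{eq:theta}, we have $2\gamma^2\int w\sigma^2=(\frac\beta2+o(1))\gamma\delta^2$. By \eqref{eq:theta} and \eqref{eq:trace}, the other two terms in the integral contribute at most $C\gamma\delta^2(\|\phi\|+\delta)=o(1)\gamma\delta^2$. With the bound on $\cB$ in \eqref{eq:apriori}, this gives
\begin{equation}\label{eq:c3}
\int\sigma r\le\Big(\frac{3\beta}4+o(1)\Big)\delta^2+\frac{\cH_+}{2\gamma}.
\end{equation}
Combining \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:c3}, we find for small $g$ that
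\[
\frac\beta8\delta^2\le\frac\delta2\big(|a_+|+|a_-|\big)+\frac{\cH_+}\gamma,
\]
and the lemma follows.
\end{proof}

Below, $c_0>0$ is a small constant depending only on the equilibrium, and the constants $C$ do not depend on $c_0$ or $c_*$. Since $\|\phi\|\ge\delta$, it suffices to find times at which $\delta>c_0\gamma^2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\alpha=|a_+(0)|$ and $\eta=\eps\gamma^{-1/2}$. By \eqref{eq:crude} and Lemma~\ref{lem:dual}, we have $|a_\pm(0)|\le C\eta$. The hypothesis reads $0<\eta^2\le c_*\gamma^2\alpha$, so $\eta\le Cc_*\gamma^2$. Once $c_0$ is fixed, we take $c_*\le c_0$ so small that $\eta\le c_0\gamma^2$.

Suppose that $\delta\le c_0\gamma^2$ on $[0,T]$, where $T=\frac2\gamma\log\frac1\alpha$. Then $m\le\delta+\eta\le2c_0\gamma^2$ on this interval. Denote by $\bar m(t)$ and $\bar a(t)$ the maxima of $m$ and of $|a_+|$ over $[0,t]$. Duhamel's formula and Lemma~\ref{lem:ode} give
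\[
|a_-(t)|\le C\eta+C\gamma^{-2}\bar m(t)^2\le C\eta+Cc_0\bar m(t).
\]
For small $c_0$, Lemma~\ref{lem:control} then yields $\bar m\le C(\bar a+\eta)$. By Young's inequality, $m^2\le Cm\bar a+C\eta^2$. Since $\alpha\le\bar a$, we conclude that
\[
|N_+|\le Cc_0\gamma\,\bar a+Cc_*\gamma\alpha\le\frac\gamma4\,\bar a .
\]

Consider the maximal subinterval of $[0,T]$ that starts at $0$ and on which $|a_+|>\bar a/2$. There
\[
\frac{\mathrm d}{\mathrm dt}|a_+|\ge\gamma|a_+|-\frac\gamma4\bar a\ge\frac\gamma2|a_+| ,
\]
so $|a_+|$ increases and coincides with $\bar a$. By continuity, the subinterval is all of $[0,T]$. Thus $|a_+(T)|\ge\alpha e^{\gamma T/2}=1$. But \eqref{eq:crude} gives $|a_+(T)|\le C\gamma^{3/2}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Now $m=\delta$. The left-hand side of \eqref{eq:step1} is nonnegative, so
\begin{equation}\label{eq:floor}
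|\cH|\le C\gamma\,\delta(t)^2\qquad\forall t\ge0 .
\end{equation}
Suppose that $\delta\le c_0\gamma^2$ on $[t_1,t_2]$, and define
\[
z(t)=e^{-\gamma(t-t_1)/2}+e^{-\gamma(t_2-t)/2},\qquad M=\max_{[t_1,t_2]}\frac\delta z .
\]
On this interval $|N_\pm|\le Cc_0\gamma Mz$ by Lemma~\ref{lem:ode}, and $|a_\pm|\le C\gamma^{3/2}$ by \eqref{eq:crude}. We integrate the equation for $a_-$ forward from $t_1$ and the equation for $a_+$ backward from $t_2$. Using $z(t')\le e^{\gamma|t-t'|/2}z(t)$, we get
\[
|a_+(t)|+|a_-(t)|\le C\gamma^{3/2}z(t)+Cc_0\gamma M\int_{t_1}^{t_2}e^{-\gamma|t-t'|}z(t')\,\mathrm dt'\le C\big(\gamma^{3/2}+c_0M\big)z(t).
\]
For small $c_0$, Lemma~\ref{lem:control} gives $M\le C\gamma^{3/2}$. At the midpoint of the interval, \eqref{eq:floor} becomes
\[
|\cH|\le C\gamma^4e^{-\gamma(t_2-t_1)/2}.
\]
Since $C\gamma^4<1$, we conclude that $t_2-t_1<\frac2\gamma\log\frac1{|\cH|}$.
\end{proof}

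\subsection{Proof of Theorems~\ref{thm:euler} and~\ref{thm:vlasov}}
For the Euler equation, $\|u-(U,0)\|_2=\|\phi\|$ and $\eps$ is comparable to $\|\omega_0-U'\|_2$. The first claim of Theorem~\ref{thm:euler} is therefore Theorem~\ref{thm:main}(i). For the Vlasov equation, $\|\phi\|$ is comparable to $\|\partial_x\phi\|_{L^2(\T)}$.

In either model, let $\rho_0=sp$ with $p$ as in the statements. In the Vlasov case $\bar f$ is bounded below on the support of $p$, so $f_0>0$ for small $s$, and $G''$ is bounded on the relevant range. In both cases $0<\eps\le C_p|s|$, while $|a(\rho_0)|=|s||a(p)|$. The hypotheses of Theorem~\ref{thm:main}(i) and (ii) thus hold for all small $s\neq0$.

Finally, for the Maxwellian we choose the extension with $F(E)=e^{-E}/\sqrt{2\pi}$ for $E\ge-1$. Then $\kappa_c=1$, and $B(f,h)=f\log(f/\bar f)-f+\bar f$ for $0\le f\le F(-1)$. For $f_0=(1+s\cos x)\bar f$ we have $\phi_0=-\kappa s\cos x$, and so
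\[
\eps^2=\frac{s^2}4+O(s^4),\qquad\cH=-\frac{(\kappa-1)s^2}4+O(s^4).
\]
Recall that $\kappa-1$ is comparable to $\gamma$. For $0<s\le\gamma^{5/2}$ we get $\eps\le\gamma^{5/2}$ and $\cH<0$, so Theorem~\ref{thm:main}(i) and (iii) apply.\qed

\subsection{Remarks and open problems}\label{sec:remarks}
Theorem~\ref{thm:main}(iii) also applies to mixing layers. For $\rho_0=sK\chi\cos x$, equation \eqref{eq:neutral} gives $\phi_0=-s\chi\cos x/(1-g)$, and hence
\[
\cH=-\frac{gs^2}{4(1-g)}+O(|s|^3).
\]
This is negative for small $s\ne0$, and the condition $\cH<0$ is open in $L^2$. So there are open sets of data, arbitrarily close to the mixing layer, for which the wave returns to size $\gamma^2$ at arbitrarily late times and never exceeds that order.

Our argument requires the equilibrium to be a decreasing function of $h$. This fails for the two-stream and bump-on-tail instabilities of a plasma, where the free energy has infinitely many negative directions. It also fails for a general asymmetric shear flow, whose vorticity is a two-valued function of the stream function. We prove nothing in these cases.

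In the cases that we do treat, we obtain the exponent of the saturation amplitude but not its constant. The formal theory predicts that, after a shift in time, $\gamma^{-2}\delta(t/\gamma)$ converges as $\gamma\to0$ to the amplitude of a solution of a universal single wave model, see \cite{Cr,BMT}. Our estimates give uniform bounds in exactly these variables, and may be a first step towards that limit. Whether the solution eventually settles on a cat's eye state is also open.

\begin{thebibliography}{99}
\bibitem{BMT} N.~J. Balmforth, P.~J. Morrison and J.-L. Thiffeault, \emph{Pattern formation in Hamiltonian systems with continuous spectra; a normal-form single-wave model}, arXiv:1303.0065.
\bibitem{BMY} J. Barr\'e, D. M\'etivier and Y.~Y. Yamaguchi, \emph{Trapping scaling for bifurcations in the Vlasov systems}, Phys. Rev. E 93 (2016).
\bibitem{CS} S.~M. Churilov and I.~G. Shukhman, \emph{The nonlinear development of disturbances in a zonal shear flow}, Geophys. Astrophys. Fluid Dyn. 38 (1987).
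\bibitem{Cr} J.~D. Crawford, \emph{Universal trapping scaling on the unstable manifold for a collisionless electrostatic mode}, Phys. Rev. Lett. 73 (1994).
\bibitem{DM} M.~G. Delgadino and L. Melzi, \emph{Quantitative stability of the Rossby--Haurwitz waves of degree two for the Euler equation on $\mathbb S^2$}, arXiv preprint, 2025.
\bibitem{Den} J. Denavit, \emph{Simulations of the single-mode, bump-on-tail instability}, Phys. Fluids 28 (1985).
\bibitem{El} T.~M. Elgindi, \emph{Remark on the stability of energy maximizers for the 2D Euler equation on $\mathbb T^2$}, arXiv:2307.12290.
\bibitem{GL} M.~E. Goldstein and S.~J. Leib, \emph{Nonlinear roll-up of externally excited free shear layers}, J. Fluid Mech. 191 (1988).
\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GS} Y. Guo and W.~A. Strauss, \emph{Nonlinear instability of double-humped equilibria}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995).
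\bibitem{IY} K. Ishioka and S. Yoden, \emph{Numerical methods of estimating bounds on the non-linear saturation of barotropic instability}, J. Meteor. Soc. Japan 74 (1996).
\bibitem{IVR} A.~V. Ivanov, S.~V. Vladimirov and P.~A. Robinson, \emph{Criticality in a Vlasov--Poisson system: a fermioniclike universality class}, Phys. Rev. E 71 (2005).
\bibitem{Lin03} Z. Lin, \emph{Instability of some ideal plane flows}, SIAM J. Math. Anal. 35 (2003).
\bibitem{Lin04} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004).
\bibitem{LZ} Z. Lin and C. Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022).
\bibitem{MP} C. Marchioro and M. Pulvirenti, \emph{Mathematical Theory of Incompressible Nonviscous Fluids}, Springer, 1994.
\bibitem{OY} S. Ogawa and Y.~Y. Yamaguchi, \emph{Landau-like theory for universality of critical exponents in quasistationary states of isolated mean-field systems}, Phys. Rev. E 91 (2015).
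\bibitem{OWM} T.~M. O'Neil, J.~H. Winfrey and J.~H. Malmberg, \emph{Nonlinear interaction of a small cold beam and a plasma}, Phys. Fluids 14 (1971).
\bibitem{Sh} T.~G. Shepherd, \emph{Rigorous bounds on the nonlinear saturation of instabilities to parallel shear flows}, J. Fluid Mech. 196 (1988).
\bibitem{SR} A. Simon and M.~N. Rosenbluth, \emph{Single-mode saturation of the bump-on-tail instability: immobile ions}, Phys. Fluids 19 (1976).
\bibitem{WWZ} F. Wang, G. Wang and X. Zhu, \emph{Quantitative stability of first Laplacian eigenstates for the incompressible Euler equation on a flat 2-torus}, arXiv:2606.12973.
\bibitem{WS} D. Wirosoetisno and T.~G. Shepherd, \emph{Nonlinear stability of Euler flows in two-dimensional periodic domains}, Geophys. Astrophys. Fluid Dyn. 90 (1999).
\bibitem{WG} G. Wolansky and M. Ghil, \emph{Nonlinear stability for saddle solutions of ideal flows and symmetry breaking}, Comm. Math. Phys. 193 (1998).
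\end{thebibliography}

\end{document}
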